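\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{cor}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\HH}{\mathbb H}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\coker}{coker}

\title{Homology cylinders and arithmetic hyperbolic 3-manifolds\\ with first homology $\Z$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that infinitely many closed arithmetic hyperbolic 3-manifolds have the integral homology of $S^1\times S^2$. The examples all cover one orbifold, and their number grows at least exponentially with the volume. They are homologically fibered of genus four and lie in infinitely many cyclic commensurability classes, in contrast with a recent finiteness theorem for arithmetic surface bundles. The construction rests on an explicit homology cylinder made of four right-angled truncated icosahedra. The corresponding question for integral homology spheres remains open.
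\end{abstract}

\section{Introduction}

Arithmetic hyperbolic 3-manifolds of large volume are expected to have large first homology, at least when they are congruence manifolds. Bergeron and Venkatesh \cite{BV} conjecture that the torsion in $H_1$ grows exponentially with the volume along congruence towers. Without the congruence hypothesis, it is natural to ask how small the homology can remain. Finiteness questions for arithmetic homology spheres go back to Long, Maclachlan and Reid \cite{LMR}; see also \cite{Reid}. It is not known whether there are infinitely many arithmetic integral homology spheres.

With rational coefficients there are several constructions. Infinite families of arithmetic rational homology spheres are due to Calegari and Dunfield \cite{CD} together with Boston and Ellenberg \cite{BE}, to Ferrari, Kolpakov and Reid \cite{FKR}, and to Lin and Lipnowski \cite{LL}. Exact control of integral homology is available when arithmeticity is dropped. Brock and Dunfield \cite{BD} prescribe $H_1$ by making a long gluing map cancel against its inverse in homology, and Abdurrahman, Adve, Giri, Lowe and Zung \cite{AAGLZ} build hyperbolic integral homology spheres with a uniform coexact spectral gap. The difficulty in the arithmetic setting is that the pieces must fit into one rigid tiling, so the gluing maps cannot be chosen freely.

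This rigidity is reflected in the following recent theorem, which answers a question arising from the work of Bowditch, Maclachlan and Reid \cite{BMR}.

\begin{thm}[Cheetham-West, Lee and Miller \cite{CLM}]\label{thm:CLM}
For each $g\ge 2$, there are finitely many cyclic commensurability classes of closed arithmetic hyperbolic 3-manifolds that fiber over the circle with fiber of genus $g$.
\end{thm}

In this paper we answer the analogue of the homology sphere question for manifolds with positive first Betti number, where the smallest possible first homology is $\Z$. We also show that Theorem \ref{thm:CLM} fails for manifolds that are surface bundles only at the level of homology. We do not settle the question for homology spheres. Section \ref{sec:spheres} identifies an obstruction to the most direct way of adapting our construction to that case.

\subsection{Results}

A \emph{homology $S^1\times S^2$} is a closed connected orientable 3-manifold with $H_1(M;\Z)\cong\Z$.

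\begin{bigthm}
There are a closed arithmetic hyperbolic 3-orbifold $\mathcal O$ and a constant $c>0$ with the following property. For all large $V$, there are at least $e^{cV}$ pairwise non-isometric manifolds of volume at most $V$ that cover $\mathcal O$ and are homology $S^1\times S^2$'s.
\end{bigthm}

The Alexander polynomial of each example is $\Phi_{10}(t)^2$, where $\Phi_m$ denotes the $m$-th cyclotomic polynomial. As in Gordon's study of cyclic covers with periodic homology \cite{Gordon}, this has a consequence for towers.

\begin{cor}
There is an infinite tower of finite covers of closed arithmetic hyperbolic 3-manifolds in which every term is a homology $S^1\times S^2$.
\end{cor}

Cyclic covers of finitely many manifolds do not account for the examples. To state this, recall that a \emph{homology cylinder} is a compact connected oriented 3-manifold $P$ with two boundary components, each of whose inclusions into $P$ is an isomorphism on integral homology. Following the terminology of Goda and Sakasai \cite{GS}, a closed manifold is \emph{homologically fibered of genus $g$} if cutting it along some closed surface of genus $g$ gives a homology cylinder. We call two closed hyperbolic manifolds with first Betti number one \emph{cyclically commensurable} if their infinite cyclic covers are isometric. This holds whenever these infinite cyclic covers factor through a common finite cyclic cover.

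\begin{bigthm}
The closed arithmetic hyperbolic homology $S^1\times S^2$'s that are homologically fibered of genus four lie in infinitely many cyclic commensurability classes.
\end{bigthm}

Both theorems come from one building block. Let $\Delta\subset\HH^3$ be the right-angled truncated icosahedron.

\begin{bigthm}
There are four hyperbolic homology cylinders $P_\delta$, indexed by $\delta\in\{\pm1\}^2$, each of which has totally geodesic boundary and is tiled by four copies of $\Delta$. They have a common boundary component $\Sigma$ of genus four. The tiling of $\Sigma$ has an orientation-preserving symmetry $h$ whose characteristic polynomial on $H_1(\Sigma;\Z)$ is $\Phi_{10}(t)^2$.
\end{bigthm}

The cylinder $P_\delta$ is not a product. It is a homology product because it is built around copies of a small acyclic 2-complex, whose cyclic presentation is Sieradski's presentation of the binary icosahedral group \cite{Sier}.

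We never compute the isomorphism that $P_\delta$ induces between the homology groups of its two ends. Instead we follow $P_\delta$ by its mirror image, which induces the inverse. This is the cancellation used in \cite{BD}, with a reflection in place of an inverse mapping class. The reflection preserves the tiling, and hence arithmeticity. We then close up a chain of such doubles with the symmetry $h$, which kills the homology of $\Sigma$.

\subsection{Brief Outline}
In Section \ref{sec:tiling} we show that manifolds tiled by $\Delta$ are arithmetic. In Section \ref{sec:cyl} we construct the cylinders and prove Theorem C. In Section \ref{sec:close} we assemble closed manifolds and compute their homology. In Section \ref{sec:count} we count these manifolds and prove Theorems A and B. Section \ref{sec:spheres} concerns homology spheres and is not used elsewhere.

\begin{remark}
Homology has integer coefficients unless others are shown. The constants $c$ and $C$ are absolute. We write $\varphi=(1+\sqrt5)/2$.
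\end{remark}

\section{The tiling}\label{sec:tiling}

This section describes the polyhedron $\Delta$ and the arithmetic group that preserves the associated tiling.

\subsection{An arithmetic reflection group}

By Andreev's theorem \cite{And}, the truncated icosahedron is realized by a compact right-angled polyhedron $\Delta\subset\HH^3$, unique up to isometry. By uniqueness, all 120 symmetries of the icosahedron act isometrically on $\Delta$. The polyhedron has twelve pentagons, one for each vertex of the icosahedron, and twenty hexagons, one for each face. The edges between two hexagons correspond to the edges of the icosahedron.

Reflections in the faces of $\Delta$ generate a tiling of $\HH^3$. Let $\Gamma$ be the full symmetry group of this tiling, and put $\mathcal O=\Gamma\backslash\HH^3$. The group $\Gamma$ is generated by the reflections $\rho_0,\dots,\rho_4$ in the faces of a fundamental domain for the symmetry group of $\Delta$. Here $\rho_0,\rho_1,\rho_2$ are the standard generators of the icosahedral group, $\rho_3$ is the reflection in a hexagon, and $\rho_4$ is the reflection in a pentagon.

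The mirror of $\rho_3$ is orthogonal to those of $\rho_0$ and $\rho_1$. It meets the mirror of $\rho_2$ at angle $\pi/4$, because the latter bisects a right angle of $\Delta$. The mirror of $\rho_4$ is orthogonal to those of $\rho_1,\rho_2,\rho_3$. Twice the Gram matrix is therefore
\[
2G=\begin{pmatrix}
2&-1&0&0&-a\\
-1&2&-\varphi&0&0\\
0&-\varphi&2&-\sqrt2&0\\
0&0&-\sqrt2&2&0\\
-a&0&0&0&2
\end{pmatrix}
\]
for some $a>0$. Five vectors in $\mathbb R^{3,1}$ are linearly dependent, so
\[
0=\det(2G)=4(1-2\varphi)-2a^2(1-\varphi).
\]
This gives $a^2=4+2\varphi$.

\begin{thm}[Vinberg \cite{Vin}]\label{thm:vin}
Let $G$ be the Gram matrix of a compact hyperbolic Coxeter polyhedron. Let $\widetilde K$ be the field generated by the entries of $G$, and let $K$ be the field generated by the cyclic products of the entries of $2G$. The reflection group is arithmetic if and only if
\begin{enumerate}
\item $\widetilde K$ is totally real,
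\item $G^\sigma$ is positive semidefinite for each embedding $\sigma$ of $\widetilde K$ that is not the identity on $K$, and
\item the cyclic products of the entries of $2G$ are algebraic integers.
\end{enumerate}
\end{thm}

\begin{prop}\label{prop:arith}
The group $\Gamma$ is a cocompact arithmetic lattice.
\end{prop}

\begin{proof}
The Coxeter diagram is a path. So every nonzero cyclic product is a product of numbers from the list $1$, $2$, $\varphi^2$, $4+2\varphi$. These are algebraic integers, and $K=\Q(\sqrt5)$.

Let $\varphi'=(1-\sqrt5)/2$. Since $4+2\varphi'>0$, the field $\widetilde K$ is totally real. If $\sigma(\varphi)=\varphi'$, then the first four leading principal minors of $2G^\sigma$ are
\[
2,\qquad 3,\qquad 6-2\varphi'^2,\qquad 2(1-2\varphi').
\]
They are all positive, and $\det G^\sigma=0$. Hence $G^\sigma$ is positive semidefinite, and Theorem \ref{thm:vin} applies.
\end{proof}

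\subsection{Tiled manifolds}

We say that a hyperbolic manifold is \emph{tiled by $\Delta$} if it is obtained from copies of $\Delta$ by identifying faces in pairs, where each identification is the restriction of a symmetry of $\Delta$. Every isometry between two pentagons is such a restriction. So is every isometry between two hexagons that comes from a bijection between the vertices of the corresponding triangles.

\begin{lem}\label{lem:cover}
A closed connected hyperbolic manifold tiled by $\Delta$ covers $\mathcal O$, and so is arithmetic.
\end{lem}

\begin{proof}
Lift the tiling to $\HH^3$. Since the identifications are restrictions of symmetries of $\Delta$, the tile across a face of a given tile is the mirror image of that tile. So the lifted tiling is congruent to the reflection tiling. The deck group preserves it, and is therefore conjugate to a subgroup of $\Gamma$. This subgroup is cocompact, so it has finite index.
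\end{proof}

Suppose that we glue all the hexagons of finitely many copies of $\Delta$ in pairs and leave the pentagons free. Suppose also that the icosahedral edges are identified in cycles of length four, with no edge identified with itself in reverse. Four right angles then meet along each interior edge, and four corners of $\Delta$ form a half-ball at each vertex. The result is a compact hyperbolic manifold with totally geodesic boundary, and its boundary is tiled by right-angled pentagons.

\section{A homology cylinder}\label{sec:cyl}

In this section we prove Theorem C. We give the gluing in terms of untruncated icosahedra.

\subsection{The gluing}

Label the vertices of the icosahedron by $N$, $S$ and $V_j$ for $j\in\Z/10$. The vertex $N$ is adjacent to the $V_j$ with $j$ even, and $S$ is adjacent to the $V_j$ with $j$ odd. The vertex $V_j$ is also adjacent to $V_{j\pm1}$ and $V_{j\pm2}$. Put $Q_j=N$ for $j$ odd and $Q_j=S$ for $j$ even. The twenty faces are
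\[
F_j=(V_{j-1},V_j,V_{j+1}),\qquad G_j=(Q_j,V_{j-1},V_{j+1}).
\]
There are three kinds of edges:
\begin{enumerate}
\item the \emph{zigzag} edge $V_jV_{j+1}$, which lies in $F_j$ and $F_{j+1}$;
\item the \emph{rim} edge $V_{j-1}V_{j+1}$, which lies in $F_j$ and $G_j$;
\item the \emph{spoke} $Q_jV_{j+1}$, which lies in $G_j$ and $G_{j+2}$.
\end{enumerate}
Color $N$ and the even $V_j$ red, and color $S$ and the odd $V_j$ blue. Then $G_j$ is entirely red for $j$ odd and entirely blue for $j$ even.

Take four copies $I^k$ of the icosahedron, where $k\in\Z/4$, and choose signs $\e_k=\pm1$. For each $k$ and each $j\equiv k\pmod 2$, make the following two identifications. We write $\e=\e_k$, and we use primes for $I^{k+1}$ and no primes for $I^k$.
\begin{align}
F_j'&\longrightarrow F_j, & (V'_{j-1},V'_j,V'_{j+1})&\longmapsto(V_{j-1},V_j,V_{j+1}),\label{eq:F}\\
G_j'&\longrightarrow G_{j-4\e}, & (Q'_j,V'_{j-\e},V'_{j+\e})&\longmapsto(V_{j-5\e},V_{j-3\e},Q_j).\label{eq:G}
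\end{align}
Every face is used exactly once, and the identifications preserve colors. Let $X$ be the quotient space. Let $P$ be the result of making the same identifications on the hexagons of four copies of $\Delta$. Topologically, $P$ is the complement in $X$ of small open neighborhoods of the vertices.

\begin{lem}\label{lem:manifold}
The space $P$ is a connected orientable hyperbolic manifold with totally geodesic boundary. Its boundary consists of two surfaces of genus four, one red and one blue.
\end{lem}

\begin{proof}
We first follow the edges. The zigzag edge $V_jV_{j+1}$ of $I^k$ lies in $F_j$ and $F_{j+1}$. One of these faces is glued to $I^{k+1}$ and the other to $I^{k-1}$, in both cases preserving labels. So the four copies of this edge form one cycle of length four.

Now fix $k$ and $i\equiv k\pmod2$, and write $Q=Q_i$. Suppose that $\e_k=1$. The case $\e_k=-1$ follows by applying the reflection $V_j\mapsto V_{-j}$ to both copies. We have the following cycle of directed edges:
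\begin{equation}\label{eq:cycle}
V_{i-1}V_{i+1}\ \sim\ Q'V'_{i+3}\ \sim\ V_{i-3}Q\ \sim\ V'_{i-1}V'_{i+1}\ \sim\ V_{i-1}V_{i+1}.
\end{equation}
The first three steps use \eqref{eq:G} with $j=i+4$, $j=i+2$ and $j=i$ respectively. The last step uses \eqref{eq:F} with $j=i$. Every rim edge and every spoke lies in exactly one such cycle. So all edge cycles have length four and preserve directions, and $P$ is a hyperbolic manifold with totally geodesic boundary.

Give $I^k$ the standard orientation multiplied by $(-1)^k$. In terms of labels, \eqref{eq:F} is the identity. The map \eqref{eq:G} is the rotation $V_j\mapsto V_{j-4\e}$ followed by a rotation of a face. Both maps join copies of opposite orientation, so $P$ is orientable.

By \eqref{eq:F}, the four copies of each $V_j$ are identified. By \eqref{eq:G} with $k$ odd, the vertex $N$ of $I^{k+1}$ is identified with every even $V_j$ of $I^k$, and the vertex $N$ of $I^k$ is identified with every even $V_j$ of $I^{k+1}$. So all red vertices are identified, and likewise all blue ones. Thus $P$ has two boundary components. Each consists of 24 right-angled pentagons, so it has area $12\pi$ and genus four.
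\end{proof}

\subsection{Acyclicity}

Let $K_r\subset X$ be the image of the faces $G_j$ with $j$ odd. Let $K_b\subset X$ be the image of those with $j$ even.

\begin{lem}\label{lem:acyclic}
The complexes $K_r$ and $K_b$ are acyclic.
\end{lem}

\begin{proof}
Each is a wedge of two complexes, one for each $k$ of the appropriate parity. Each wedge summand has one vertex, five edges and five triangles. As before, we may assume that $\e_k=1$.

Let $x_i$ be the directed edge given by the cycle \eqref{eq:cycle}, where $i\in\Z/10$ and $i\equiv k\pmod 2$. Then $V_{i-1}Q=x_{i+2}$ and $V_{i+1}Q=x_{i+4}$. Hence
\[
\partial G_i=x_i-x_{i+2}+x_{i+4}.
\]
Adding the relations for $i$ and $i+2$ gives $x_{i+6}=-x_i$ in first homology. So $x_{i+2}=x_{i+12}=x_i$, and the relation for $i$ becomes $x_i=0$. The cellular boundary map $\Z^5\to\Z^5$ is therefore onto, and so it is an isomorphism.
\end{proof}

\begin{prop}\label{prop:cyl}
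For every choice of signs, $P$ is a homology cylinder.
\end{prop}

\begin{proof}
Triangulate each icosahedron by coning from $N$ over the fifteen faces that do not contain $N$. This adds no vertices. The simplices with only red vertices are those of $K_r$, and the simplices with only blue vertices are those of $K_b$.

Let $f\colon X\to[0,1]$ be affine on each tetrahedron, equal to $0$ at the red vertex and to $1$ at the blue vertex. Then $F=f^{-1}(1/2)$ is a closed surface. It cuts $X$ into $X_r=f^{-1}[0,1/2]$ and $X_b=f^{-1}[1/2,1]$. Each tetrahedron is the join of its red face and its blue face. Sliding along the join segments deformation retracts $X_r$ onto $K_r$ and $X_b$ onto $K_b$.

Write $P=P_r\cup_FP_b$ for the corresponding decomposition of $P$. Let $\Sigma_r$ and $\Sigma_b$ be the red and blue boundary components. The space $X_r$ is $P_r$ with a cone attached along $\Sigma_r$. By Lemma \ref{lem:acyclic},
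\[
H_*(P_r,\Sigma_r)\cong\widetilde H_*(X_r)\cong\widetilde H_*(K_r)=0.
\]
Since $\partial P_r=\Sigma_r\sqcup F$, Lefschetz duality gives $H_*(P_r,F)=0$. In the same way, $H_*(P_b,\Sigma_b)=H_*(P_b,F)=0$.

Excision now gives $H_*(P,P_r)\cong H_*(P_b,F)=0$. The exact sequence of the triple $(P,P_r,\Sigma_r)$ shows that $H_*(P,\Sigma_r)=0$. The same argument applies to $\Sigma_b$.
\end{proof}

\subsection{Symmetries of the red boundary}

From now on we fix $\e_1=\e_3=1$. We write $P_\delta$ for the cylinder with $(\e_0,\e_2)=\delta$. The signs $\e_0$ and $\e_2$ only affect faces that are entirely blue. So all four cylinders have the same red boundary, with the same labeled tiling. We call this surface $\Sigma$.

Let $g$ be the rotation $V_j\mapsto V_{j+2}$, applied to all four icosahedra. Let $s$ be the label-preserving map $I^k\to I^{k+2}$. Both respect the identifications of all faces that contain a red vertex. They therefore induce commuting, orientation-preserving symmetries of the tiled surface $\Sigma$, of orders five and two.

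\begin{lem}\label{lem:sym}
On $H_1(\Sigma)$, the map $s$ acts as $-1$, and $g$ has characteristic polynomial $\Phi_5(t)^2$.
\end{lem}

\begin{proof}
Suppose that an orientation-preserving isometry $u$ of $\Sigma$ has prime order $p$ and has $m$ fixed points. The Riemann--Hurwitz formula gives
\[
p\,\chi(\Sigma/\langle u\rangle)=(p-1)m-6.
\]
The rotation $g$ fixes the centers of the four pentagons labeled $N$. The involution $s$ preserves each of the ten cycles of zigzag edges, so it fixes their ten red endpoints. In both cases the formula gives $\chi(\Sigma/\langle u\rangle)\ge2$, so the quotient is a sphere.

By the transfer, neither map fixes a nonzero vector in $H_1(\Sigma;\Q)\cong\Q^8$. Thus $s_*=-1$, and the rational matrix $g_*$ has only primitive fifth roots of unity as eigenvalues.
\end{proof}

\begin{thmC}
The four manifolds $P_\delta$ are hyperbolic homology cylinders with totally geodesic boundary, each tiled by four copies of $\Delta$. They share the genus four boundary component $\Sigma$. The symmetry $h=gs$ of $\Sigma$ preserves orientation and has characteristic polynomial $\Phi_{10}(t)^2$ on $H_1(\Sigma)$.
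\end{thmC}

\begin{proof}
The statements about $P_\delta$ are Lemma \ref{lem:manifold} and Proposition \ref{prop:cyl}. By Lemma \ref{lem:sym}, $h_*=-g_*$, and $\Phi_5(-t)=\Phi_{10}(t)$.
\end{proof}

\section{Closing up}\label{sec:close}

We now use the cylinders to build closed manifolds. Let $D_\delta$ be the double of $P_\delta$ along its blue boundary. It is tiled by eight copies of $\Delta$. Its two boundary components are identified with $\Sigma$ by the inclusion $i_0\colon\Sigma\to P_\delta\subset D_\delta$ and by its mirror image $i_1$.

\begin{lem}\label{lem:double}
The maps $i_0$ and $i_1$ induce the same isomorphism $H_*(\Sigma)\to H_*(D_\delta)$.
\end{lem}

\begin{proof}
By excision and Proposition \ref{prop:cyl}, we have $H_*(D_\delta,P_\delta)=0$. So the folding retraction $r\colon D_\delta\to P_\delta$ is an isomorphism on homology. Both $ri_0$ and $ri_1$ are the inclusion $\Sigma\to P_\delta$, which is also an isomorphism on homology.
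\end{proof}

Let $w=\delta_1\cdots\delta_n$ be a word of length $n\ge1$ in the four-letter alphabet $\{\pm1\}^2$. Glue the end $i_1$ of $D_{\delta_l}$ to the end $i_0$ of $D_{\delta_{l+1}}$ by the identity of $\Sigma$, for $1\le l<n$. Call the resulting chain $Y_w$, and again denote its two ends by $i_0$ and $i_1$. Define
\[
M_w=Y_w\big/\big(i_1(x)\sim i_0(hx)\big).
\]

\begin{prop}\label{prop:Mw}
The manifold $M_w$ is a closed arithmetic hyperbolic homology $S^1\times S^2$ that covers $\mathcal O$. It has volume $8n\vol(\Delta)$ and is homologically fibered of genus four. Its connected cyclic cover of any degree prime to $10$ is also a homology $S^1\times S^2$.
\end{prop}

\begin{proof}
All the gluings are isometries between totally geodesic surfaces, and they preserve the tilings by pentagons. So $M_w$ is a closed hyperbolic manifold tiled by $8n$ copies of $\Delta$. By Lemma \ref{lem:cover}, it covers $\mathcal O$ and is arithmetic. The two ends of each double induce opposite orientations on $\Sigma$, and $h$ preserves orientation. So $M_w$ is orientable.

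By Lemma \ref{lem:double} and the Mayer--Vietoris sequence, the two ends of $Y_w$ induce the same isomorphism $H_*(\Sigma)\to H_*(Y_w)$. In particular, $Y_w$ is a homology cylinder. The Mayer--Vietoris sequence of the final gluing gives
\[
0\longrightarrow\coker\big(1-h_*\colon H_1(\Sigma)\to H_1(\Sigma)\big)\longrightarrow H_1(M_w)\longrightarrow\Z\longrightarrow0.
\]
By Theorem C, $\det(1-h_*)=\Phi_{10}(1)^2=1$. Hence $H_1(M_w)\cong\Z$.

The cyclic cover of degree $m$ consists of $m$ copies of $Y_w$ glued in a cycle by $h$. The same sequence computes its homology, with $h^m$ in place of $h$. If $m$ is prime to $10$, then $h_*^m$ again has characteristic polynomial $\Phi_{10}(t)^2$, so the cokernel vanishes.
\end{proof}

The cyclic covers of degrees $3,9,27,\dots$ of any one $M_w$ form the tower in the Corollary. The proof also identifies the first homology of the infinite cyclic cover with $H_1(\Sigma)$, with a generator of the deck group acting by $h_*$. So the Alexander polynomial of $M_w$ is $\Phi_{10}(t)^2$.

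\begin{remark}
No $M_w$ fibers over the circle, which is consistent with Theorem \ref{thm:CLM}. Indeed, $\Sigma$ lifts to the infinite cyclic cover. If $M_w$ fibered, then $\pi_1\Sigma$ would be a closed surface subgroup of the fiber group, and so would have finite index in it. But the limit set of $\pi_1\Sigma$ is a circle, while that of a fiber group is the whole sphere.
\end{remark}

\section{Counting}\label{sec:count}

It remains to show that different words usually give different manifolds. We show that $w$ can be read from $M_w$ once the position of $\Sigma$ is known, and that there are few possible positions.

Fix an identification $\Sigma=\Lambda\backslash\HH^2$, where $\HH^2\subset\HH^3$ and $\Lambda<\Isom^+(\HH^3)$ preserves each side of $\HH^2$. A \emph{marking} of a complete orientable hyperbolic 3-manifold is a totally geodesic isometric immersion of $\Sigma$, together with a choice of side. Equivalently, a marking of $\Pi\backslash\HH^3$ is a coset $\Pi u\in\Pi\backslash\Isom(\HH^3)$ with $u\Lambda u^{-1}\subset\Pi$.

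The \emph{standard marking} of $M_w$ is $i_0$, with the side that points into $D_{\delta_1}$. We use the same name for any lift of it to the infinite cyclic cover $M_w^\infty$.

\begin{lem}\label{lem:read}
Let $w$ and $w'$ be words of the same length. Suppose that there is an isometry $M_w\to M_{w'}$, or an isometry $M_w^\infty\to M_{w'}^\infty$, that takes a standard marking to a standard marking. Then $w=w'$.
\end{lem}

\begin{proof}
A marking determines the tiling. Indeed, one pentagon of $\Sigma$ and the chosen side determine one tile, and the other tiles are obtained from it by reflections. So the isometry preserves the tilings.

Each of the four tiles of $P_{\delta_1}$ meets $\Sigma$ in a pentagon labeled $N$. The labels on the sides of this pentagon determine the labels of the whole tile. So the isometry preserves the labels of these four tiles. The two signs in \eqref{eq:G} give different face identifications, and hence $\delta_1=\delta_1'$.

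The other half of $D_{\delta_1}$ is obtained by reflecting these tiles in their blue pentagons, so the isometry preserves its labels too. It therefore preserves the marking given by the next copy of $\Sigma$. Repeating the argument gives $\delta_l=\delta_l'$ for every $l$.
\end{proof}

\begin{lem}\label{lem:few}
There is a constant $C$ such that every closed orientable manifold $M$ that covers $\mathcal O$ has at most $C\vol(M)$ markings.
\end{lem}

\begin{proof}
Write $M=\Pi\backslash\HH^3$ with $\Pi<\Gamma$. Since $\Gamma$ is cocompact and $\Pi$ is torsion-free, there is an $\ell>0$, independent of $M$, such that each nontrivial element of $\Pi$ moves every point by at least $\ell$.

Fix $o\in\HH^3$ and generators $a_1,\dots,a_8$ of $\Lambda$. Choose a neighborhood $U$ of the identity in $\Isom^+(\HH^3)$ with the following property: for each $v\in U$, the isometry $v$ and the commutators $va_iv^{-1}a_i^{-1}$ move $o$ by less than $\ell$.

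Suppose that $\Pi u$ and $\Pi uv$ are both markings, with $v\in U$. Then $u(va_iv^{-1}a_i^{-1})u^{-1}$ lies in $\Pi$ and moves $uo$ by less than $\ell$. So it is trivial, and $v$ centralizes $\Lambda$. It follows that $v$ fixes the boundary circle of $\HH^2$ pointwise. Since $v$ preserves orientation, $v=1$.

Now choose an open neighborhood $U_0$ of the identity with $U_0U_0^{-1}\subset U$. As $\Pi u$ runs over the markings, the sets $\Pi uU_0$ are pairwise disjoint by the previous paragraph. Each is an embedded copy of $U_0$, because the elements of $U$ move $o$ by less than $\ell$. The Haar measure of $\Pi\backslash\Isom(\HH^3)$ is a fixed multiple of $\vol(M)$, and the lemma follows.
\end{proof}

We can now prove the first two theorems of the introduction.

\begin{thmA}
There is a constant $c>0$ such that, for all large $V$, at least $e^{cV}$ pairwise non-isometric homology $S^1\times S^2$'s of volume at most $V$ cover the closed arithmetic orbifold $\mathcal O$.
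\end{thmA}

\begin{proof}
Let $n=\lfloor V/(8\vol\Delta)\rfloor$. By Proposition \ref{prop:Mw}, each of the $4^n$ words of length $n$ gives a homology $S^1\times S^2$ that covers $\mathcal O$ and has volume at most $V$.

Fix one such manifold $M$. For each word $w$ of length $n$ with $M_w$ isometric to $M$, choose an isometry and use it to carry the standard marking to $M$. By Lemma \ref{lem:read}, different words give different markings. By Lemma \ref{lem:few}, there are at most $CV$ such words. So there are at least $4^n/(CV)$ isometry classes, and any $c<\log4/(8\vol\Delta)$ works.
\end{proof}

\begin{thmB}
The manifolds $M_w$ lie in infinitely many cyclic commensurability classes.
\end{thmB}

\begin{proof}
Fix $M=M_{w_0}$, and let $M^\infty$ be its infinite cyclic cover. Each word $w$ of length $n$ with $M_w^\infty$ isometric to $M^\infty$ gives a marking of $M^\infty$, and hence a marking of $M$.

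If two such words give the same marking of $M$, then their markings of $M^\infty$ differ by a deck transformation. The two words are then equal, by Lemma \ref{lem:read}. So for every $n$, the class of $M$ contains $M_w$ for at most $C\vol(M)$ words of length $n$. This bound does not depend on $n$, and there are $4^n$ words of length $n$. Hence finitely many classes cannot contain all the $M_w$.
\end{proof}

\section{Homology spheres}\label{sec:spheres}

Lemma \ref{lem:double} reduces the homology sphere question to finding a single example of a suitable kind. Suppose that some integral homology sphere tiled by $\Delta$ contains $\Sigma$ as an embedded union of pentagons. Cutting along $\Sigma$ and inserting the chains $Y_w$ does not change the homology. It would therefore produce infinitely many arithmetic integral homology spheres.

We do not know such an example. The rotation $g$ extends over every $P_\delta$, so it is natural to look for caps over which it also extends. The next proposition shows that this cannot succeed.

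\begin{prop}
Let $M$ be a closed connected orientable manifold tiled by $\Delta$ that contains the interior of some $P_\delta$ as a union of tiles. Suppose that $g$ extends to a symmetry of the tiling of $M$. Then $M$ is not an integral homology sphere.
\end{prop}

\begin{proof}
Suppose that it is. The relations $(\rho_i\rho_3)^m=1$ of $\Gamma$ all have $m$ even. So there is a homomorphism $\Gamma\to\Z/2$ that sends $\rho_3$ to $1$ and the other generators to $0$. It vanishes on the perfect group $\pi_1M$. It therefore divides the tiles of $M$ into two classes, such that the class changes across every hexagon and stays the same across every pentagon. In particular, $I^1$ and $I^2$ lie in different classes.

The extension of $g$ has order five and fixes the axis from $N$ to $S$ in each $I^k$. Such an axis leaves its tile orthogonally through the center of a pentagon, and then continues along a five-fold axis of the next tile. It never crosses a hexagon. So the axes of $I^1$ and $I^2$ lie in different components of the fixed set, and each of these components is a closed geodesic.

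By Smith's theorem \cite[Chapter III]{Bredon}, the fixed set of a $\Z/5$-action on a $\Z/5$-homology sphere is again a $\Z/5$-homology sphere. It therefore cannot contain two disjoint circles as components. This is a contradiction.
\end{proof}

\end{document}
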